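\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amsthm,amssymb,a4wide}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}

\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\theoremstyle{plain}
\newtheorem{theorem}[defn]{Theorem}
\newtheorem{prop}[defn]{Proposition}
\newtheorem{lem}[defn]{Lemma}

\title{The FBI transform on complex hyperbolic manifolds and the support of
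semiclassical measures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that every semiclassical measure of the Laplacian on a compact complex
hyperbolic manifold has full support, as conjectured by Athreya, Dyatlov and Miller.
In particular, the mass of normalised eigenfunctions on any non-empty open set is
bounded from below independently of the eigenvalue. As an application, the complex
zeros of eigenfunctions equidistribute in a Grauert tube, with no exceptional
subsequence.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $M$ be a compact quotient of the unit ball of $\C^d$, $d\geq 2$, with its complex
hyperbolic metric. Can a sequence of normalised Laplace eigenfunctions tend to zero
in $L^2(U)$, for some non-empty open set $U\subset M$?

The question concerns the support of \emph{semiclassical measures}, the flow-invariant
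probability measures $\mu$ on $S^*M$ such that
$\langle A\varphi_j,\varphi_j\rangle\to\int\sigma(A)\dd\mu$ for all pseudodifferential
operators $A$ of order $0$, along a sequence of eigenfunctions. On hyperbolic surfaces
these measures have full support \cite{DJ}. In the complex hyperbolic case, Athreya,
Dyatlov and Miller \cite{ADM} proved that the support contains $S^*\Sigma$ for some
compact totally geodesic complex submanifold $\Sigma$, and conjectured that it is
always the whole of $S^*M$ (\cite{ADM}, Conjecture 1.4). We prove this conjecture in
Theorem \ref{thm:main}.

Like Deleporte \cite{Del}, we use an FBI transform to carry
a microlocal problem to the boundary of a Grauert tube, where it becomes a local one.
We then compare it with a flat model on which everything is explicit. We make this
comparison between two instants separated by the Ehrenfest time. The model turns out
to be the Euclidean Fourier transform.

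The geodesic flow has one fast unstable and one fast stable direction. A geodesic which
makes a long visit to $\Sigma$ is constrained in the first direction while it
approaches $\Sigma$, and in the second while it leaves. If almost all the time is
spent in such visits, each constraint holds half of the time, which is exactly what the
uncertainty principle tolerates. The main work is to exclude this case of equality. It
would force the exits from $\Sigma$ to resonate with arithmetic progressions, and such
a resonance is destroyed by moving the entry point.

\subsection{What this article contains}

Section \ref{sec:geom} fixes the geometric notation and introduces the \emph{depth} of a
geodesic near a finite family of submanifolds. Section \ref{sec:fbi} presents the FBI
transform and its squeezed versions. Its main statement is the reduction to the flat
model, Proposition \ref{prop:flat}.

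In Section \ref{sec:conc} we show that a semiclassical measure without full support is
carried by totally geodesic submanifolds, and we bound the duration of the visits.
Section \ref{sec:count} contains the counting estimates, and an uncertainty inequality
which gains a definite amount at each exit. Theorem \ref{thm:main} is stated and proved
in Section \ref{sec:main}, and applied to complex zeros in Section \ref{sec:appl}. The
Appendix gathers the elementary facts on the Fourier transform that we use.

\subsection{Comparison with earlier work}

The theorem of Dyatlov and Jin \cite{DJ}, and its extension to variable curvature
\cite{DJN}, rest on the fractal uncertainty principle \cite{BD}. In higher dimension,
\cite{ADM} and its real hyperbolic counterpart \cite{KM} give full support when there is
no proper totally geodesic submanifold of the relevant kind. This leaves out, for every
$d\geq2$, arithmetic ball quotients which contain infinitely many such submanifolds.
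The obstacle is a real one in linear models: for quantum cat maps, semiclassical
measures can be carried by proper subtori \cite{Kel,DJez}.

From \cite{ADM} we take the idea of working along the fast directions, and the
description of orbit closures, a consequence of Ratner's theorem. Instead of the fractal
uncertainty principle we use Beurling's gap theorem. From \cite{Del} we take the
description of the FBI transform recalled in Section \ref{sec:grauert}. Its exponentially precise remainders are not needed, because
the homogeneity of the ball gives exact formulas. Lifting eigenfunctions to the group
is classical \cite{SV}, as is the use of localised vectors \cite{NV}.

The count of visits in Proposition \ref{prop:steps} is modelled on the count of cusp
excursions in \cite{ELMV}. Additive energy was brought into uncertainty principles in
\cite{DZ}. The nonlinearity of M\"obius maps is used by Cohen and Dyatlov \cite{CD} to
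obtain a gain for sets of dimension $\frac12$; see also \cite{CLT} for the related
problem of escape of mass into a cusp. Our gain is obtained differently, from van der
Corput's lemma and the argument of Stein and Tomas \cite{Tom}.

\section{Complex hyperbolic quotients}\label{sec:geom}

This section collects the geometric facts needed later.

\subsection{Slow and fast horocycles}

Equip $\C e_+\oplus\C^{d-1}\oplus\C e_-$ with the Hermitian form, linear in its first
argument and standard on $\C^{d-1}$, for which $e_\pm$ are isotropic, orthogonal to
$\C^{d-1}$, and $\langle e_+,e_-\rangle=1$. Let $G=SU(d,1)$ be its special unitary group
and $K$ the stabiliser of $\C(e_+-e_-)$. Our manifold is $M=\Gamma\backslash G/K$, with
curvature in $[-4,-1]$. We give $\cX=\Gamma\backslash G$ its Haar probability measure and
the distance induced by a left-invariant metric.

Let $a_t$ act by $e^{\pm t}$ on $e_\pm$ and trivially on $\C^{d-1}$. For
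$(z,x)\in\C^{d-1}\times\R$, let $n^\pm(z,x)$ fix $e_\mp$ and satisfy
\[
n^\pm(z,x)e_\pm=e_\pm+z+(ix-\tfrac12|z|^2)e_\mp,\qquad
n^\pm(z,x)z'=z'-\langle z',z\rangle e_\mp .
\]
These elements form two groups $N^\pm$, with law
$(z,x)(z',x')=(z+z',x+x'+\im\langle z,z'\rangle)$. One has
$a_{-t}n^\pm(z,x)a_t=n^\pm(e^{\pm t}z,e^{\pm2t}x)$.

\begin{defn}
The elements $n^\pm(z,0)$ are called \emph{slow}, and the elements $u^\pm_x=n^\pm(0,x)$
are called \emph{fast}. Their \emph{size at time $t$} is $e^{\pm t}|z|$, respectively
$e^{\pm2t}|x|$. A \emph{displacement} is a right multiplication by a product of a
bounded number of slow or fast elements.
\end{defn}

A direct computation gives, for $xy<1$,
\begin{equation}\label{eq:mobius}
u^-_yu^+_x=u^+_{x/(1-xy)}\,a_{\log(1-xy)}\,u^-_{y/(1-xy)}.
\end{equation}
The slow directions span a subspace of the Lie algebra which is invariant under
$u_x^+$. Hence, for $k=u^+_xa_s$ with $|x|\leq10$ and $s\geq0$,
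\begin{equation}\label{eq:conj}
\dist(k^{-1}n^\pm(z,0)k,1)\leq Ce^s|z|,\qquad \dist(k^{-1}u^\pm_yk,1)\leq Ce^{2s}|y|.
\end{equation}

The space $\cX$ fibres over $S^*M$, and $g\mapsto ga_t$ lifts the geodesic flow. We
identify subsets of $S^*M$ with their preimages, and measures with their lifts which are
uniform in the fibres. A \emph{special submanifold} is a compact immersed totally
geodesic complex submanifold $\Sigma\subset M$ of positive dimension. There are
countably many, since a lift of $\Sigma$ is determined by its stabiliser in $\Gamma$,
which is finitely generated.

\begin{prop}[\cite{ADM}]\label{prop:ratner}
For every $g\in\cX$ and either sign, the closure of the image of
$\{gu^\pm_xa_t:x,t\in\R\}$ in $S^*M$ is $S^*\Sigma$ for a special submanifold $\Sigma$.
\end{prop}

Let $\cK\subset S^*M$ be closed and flow-invariant, and let $\cK'$ be the union of the
sets $S^*\Sigma$ that it contains. These sets are invariant under $u^\pm$, so that, for
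either sign,
\begin{equation}\label{eq:Kprime}
\cK'=\{g\in\cX:\ gu^\pm_x\in\cK\text{ for all }x\in\R\}.
\end{equation}

\subsection{Depth}

Consider finitely many proper special submanifolds, and let $\cK_\cP$ be the union of
their cosphere bundles. Each of their lifts to the ball is the set of negative lines
orthogonal to a non-zero positive subspace $P\subset\C^{d+1}$. Let $\cP$ be the family of
these subspaces, which we also call lifts, and let $\Pi_P$ be the orthogonal projector
onto $P$.

\begin{defn}
For $g\in G$, let $\alpha_P(g)=\Pi_P(ge_+)$ and $\beta_P(g)=\Pi_P(ge_-)$. The
\emph{depths} are
\[
D_P=-\log\max(|\alpha_P|,|\beta_P|),\qquad D=\max\Big(0,\sup_{P\in\cP}D_P\Big).
\]
\end{defn}

The function $D$ descends to $\cX$, and $\cK_\cP=\{D=+\infty\}$. The condition
$D_P(g)\geq-R$ bounds the distance from $gK$ to the lift. By local finiteness it holds
for at most $C_R$ lifts, and for those the linear map $\Pi_Pg$ has norm at most $C_R$.
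Moreover
\begin{equation}\label{eq:move}
\alpha_P(gn^+(z,x))=\alpha_P(g)+\Pi_P(gz)+(ix-\tfrac12|z|^2)\beta_P(g),\qquad
\beta_P(gn^+(z,x))=\beta_P(g),
\end{equation}
and the same holds for $n^-$ with $\alpha$ and $\beta$ exchanged. The function
$t\mapsto D_P(ga_t)$ has slope $+1$ while $|\alpha_P|<|\beta_P|$, and slope $-1$
afterwards.

\section{The FBI transform and its flat model}\label{sec:fbi}

Consider a sequence of normalised eigenfunctions,
$-\Delta\varphi=(d^2+\lambda^2)\varphi$, with $\lambda\to+\infty$, which admits a
semiclassical measure. Limits are taken along this sequence. We write
\[
h=\lambda^{-1},\qquad T=\tfrac12\log\lambda .
\]

\subsection{Grauert tubes and wave packets}\label{sec:grauert}

Let $\pi$ be the action $\pi(g)F=F\circ g^{-1}$ on functions on the isotropic cone such
that $F(cZ)=|c|^{-d+i\lambda}F(Z)$. Restriction to $N^+e_+$ realises it as a unitary
representation on $L^2(N^+)$, which is irreducible \cite{Kos}. The group $N^+$ acts by
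left translations. With $\zeta=ix-\frac12|z|^2$ and
$j=1+\langle z,w\rangle-\zeta(iy+\frac12|w|^2)$, one finds
\begin{align}
\pi(a_t)v(z,x)&=e^{(d-i\lambda)t}v(e^tz,e^{2t}x),\nonumber\\
\pi(n^-(w,y))v(z,x)&=|j|^{-d+i\lambda}\,v\big((z-\zeta w)/j,\ \im(\zeta/j)\big).
\label{eq:nminus}
\end{align}
The unit $K$-invariant vector $v_0$ is a multiple of $|1-\zeta|^{-d+i\lambda}$. The
vectors $v_0$ and $\varphi\in L^2(\cX)$ have the same matrix coefficient, the spherical
function. Therefore there is a linear isometry $v\mapsto\Phi_v$ from $L^2(N^+)$ into
$L^2(\cX)$ with
\[
\Phi_{v_0}=\varphi,\qquad \Phi_{\pi(g')v}(g)=\Phi_v(gg').
\]
For $\|v\|=1$, let $m_v$ be the probability measure $|\Phi_v|^2\dd g$.

\begin{defn}
A \emph{packet of widths $(p,q)$} is a vector
$v(z,x)=p^{1-d}q^{-1/2}V(z/p,x/q)$. Here $V$ is a fixed Schwartz function of norm $1$,
and $p,q$ depend on $h$ and lie between two fixed powers of $h$. We let $m$ be the
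measure $m_v$ for the Gaussian packet of widths $(\sqrt h,\sqrt h)$.
\end{defn}

If $g$ has law $m_v$, then $ga_t$ has the law associated with the packet of widths
$(e^tp,e^{2t}q)$.

For small $\tau>0$, let $X_\tau\simeq S^*M$ be the boundary of the Grauert tube of radius
$\tau$. The operator $\mathcal T$ which sends $f$ to the holomorphic extension of
$e^{-\tau\sqrt{-\Delta}}f$, restricted to $X_\tau$, is an FBI transform. For
$b\in C^\infty(X_\tau)$, the operator $\mathcal T^*b\mathcal T$ is pseudodifferential,
with principal symbol $c|\xi|^{-(2d-1)/2}b$, up to the flip $\xi\mapsto-\xi$ (see
\cite{BdM,Zel}, and Section 6.1 of \cite{Del}). By homogeneity, $c>0$ is constant. The
normalised measures $|\varphi^\C|^2$ on $X_\tau$ thus converge to the semiclassical
measure, up to the flip. We call this limit $\mu$; the flip is irrelevant to full
support.

Continuing $\varphi(ga_t)=\Phi_{\pi(a_t)v_0}(g)$ to $t=i\tau$, we see that this normalised
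measure is $m_v$, where $v$ is proportional to
\[
\Theta^{(-d+i\lambda)/2},\qquad
\Theta=1+e^{2i\tau}|z|^2+e^{4i\tau}(\tfrac14|z|^4+x^2).
\]
Since $\arg\Theta\geq c\min(1,|z|^2+x^2)$, dominated convergence shows that $v$ differs
by $o(1)$ in $L^2$ from a packet of widths $(\sqrt h,\sqrt h)$.

\subsection{Reduction to the Fourier transform}

Let $\cF:L^2(N^+)\to L^2(N^-)$ be the unitary Fourier transform with kernel proportional
to $e^{i\phi/h}$, where $\phi((z,x),(w,y))=\re\langle z,w\rangle+xy$.

\begin{prop}\label{prop:flat}
Let $v,v'$ be packets of widths $(p,q)$ and $(p',q')$. Suppose that $p'/p$ and $q'/q$
tend to infinity and are $o(h^{-1/2})$, and that $pp'=o(q)$ and $hq'=o(pp')$. For
$n^\pm\in N^\pm$, set
\[
f^+_g(n^+)=v'(n^+)\,\Phi_v(gn^+),\qquad
f^-_g(n^-)=(\cF v)((n^-)^{-1})\,\Phi_{v'}(gn^-).
\]
Then $\|f^--\cF f^+\|_{L^2(\cX\times N^-)}\to0$.
\end{prop}

\begin{proof}
Since $\Phi$ is an equivariant isometry, this norm is the distance in
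$L^2(N^+\times N^-)$ between the kernels
\[
(\cF v)((n^-)^{-1})\,\pi(n^-)v'(n^+)\quad\text{and}\quad
(2\pi h)^{\frac12-d}\int_{N^+}e^{i\phi(n^+\nu^{-1},n^-)/h}v'(n^+\nu^{-1})v(\nu)\dd\nu .
\]
Both have norm $1$. Divide them by $e^{i\phi(n^+,n^-)/h}$, and rescale $(z,x,w,y)$
unitarily by $(p',q',h/p,h/q)$. It is enough to show that both converge pointwise to the
product of the profiles of $v'$ and of $(\cF v)(-\,\cdot)$. Indeed this product has norm
$1$, and pointwise convergence without loss of norm implies convergence in $L^2$.

Fix the rescaled variables. The hypotheses give
\[
|j-1|\leq C\big(hp'/p+(p'^2+q')(h^2/p^2+h/q)\big)=o(h^{1/2}),\qquad |z|^2|w|^2=o(h),
\]
so that $\log|j|=\phi+o(h)$. They also give $(z-\zeta w)/j=z+o(p')$ and
$\im(\zeta/j)=x+o(q')$. By \eqref{eq:nminus}, this settles the first kernel.

In the second kernel, $\nu$ has size $(p,q)$. The group law then differs from addition by
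$O(pp')=o(q)$ in the last coordinate, and dominated convergence applies.
\end{proof}

We use this proposition in probabilistic language. Draw $g$ with density $\|f^+_g\|^2$,
and then draw $n^+$ and $n^-$ independently, with densities proportional to
$|f^\pm_g|^2$. Up to $o(1)$ in total variation, $(g,n^\pm)$ has density $|f^\pm|^2$. Thus
$gn^+$ has law $m_v$, and $gn^-$ has law $m_{v'}$. By Lemma \ref{lem:basic}, for all
measurable sets $\Omega\subset\cX$, $X_g\subset N^+$ and $Y_g\subset N^-$,
\begin{equation}\label{eq:excl}
\PP(g\in\Omega,\,n^+\in X_g)+\PP(g\in\Omega,\,n^-\in Y_g)\leq
\PP(g\in\Omega)+\sup_g\|\one_{Y_g}\cF\one_{X_g}\|+o(1),
\end{equation}
where the remainder does not depend on the sets.

Given $t_c\in\R$, we will observe the two points at instants $T$ apart:
\begin{equation}\label{eq:observe}
o_\pm=ga_{\pm T/2-t_c},\qquad g^\pm=gn^\pm a_{\pm T/2-t_c}.
\end{equation}
In the coordinates defined by $g^+=o_+n^+(z,x)$ and $g^-=o_-n^-(w,y)$, the phase of $\cF$
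is
\begin{equation}\label{eq:phase}
e^T\re\langle z,w\rangle+xy .
\end{equation}

\begin{prop}\label{prop:couple}
Let $v_1,v_2$ be packets whose widths satisfy $h^{1-\delta}q_i\leq p_i^2\leq h^\delta q_i$
for some $\delta>0$, and let $\omega\to+\infty$. There is a coupling of $m_{v_1}$ and
$m_{v_2}$ under which, with probability tending to $1$, the two points differ by a
displacement whose factors $n^+(z,0)$, $u^+_x$, $n^-(w,0)$, $u^-_y$ satisfy
\[
|z|\leq\omega\max_ip_i,\quad |x|\leq\omega\max_iq_i,\quad
|w|\leq\omega\max_i h/p_i,\quad |y|\leq\omega\max_ih/q_i .
\]
In particular, $m$ converges weakly to $\mu$.
\end{prop}

\begin{proof}
We may assume that $\delta<\frac12$ and $\omega\leq T$. Suppose first that the ratios of
the widths lie in $[h^{\delta/4},h^{-\delta/4}]$. Then Proposition \ref{prop:flat} applies
to each $v_i$ and to the Gaussian $v'$ of widths $\sqrt\omega(\max p_i,\max q_i)$. The
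pair $(gn^+,gn^-)$ couples $m_{v_i}$ with $m_{v'}$, and we compose the two couplings.

In general, interpolate the widths geometrically in a bounded number of stages, which
preserves the hypothesis. The last claim follows from Section \ref{sec:grauert}.
\end{proof}

Since the widths are arbitrary sequences, such statements hold uniformly in their
parameters. This applies in particular to the comparison of $g$ and $ga_t$ under $m$.

\subsection{Distribution of the depth}

\begin{prop}\label{prop:depth}
Fix $\cP$. There is $C$ such that, for small $\eps>0$ and for $R,D_0\geq2$:
\begin{enumerate}
\item $\limsup m\big(\exists P:\ D_0\leq D_P\leq(1-\eps)T,\
R^{-1}\leq|\alpha_P|/|\beta_P|\leq R\big)\leq C\log R/D_0$;
\item $\limsup m(|D-T/2|\leq\eps T)\leq C\eps$;
\item $\limsup m(D\geq(1-\eps)T)$ tends to $0$ with $\eps$.
\end{enumerate}
\end{prop}

\begin{proof}
For item 1, Proposition \ref{prop:couple} and \eqref{eq:move} allow us to replace $g$ by
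$ga_t$, for $0\leq t\leq D_0/2$, at the price of changing $D_0$ into $D_0-1$ and $R$ into
$2R$. Average over $t$. The lifts involved satisfy $D_P(g)\geq0$, so their number is
bounded, and each has its ratio in the given range for a time $O(\log R)$. Item 2 is
proved in the same way, by averaging over $|t|\leq T/10$.

For item 3, let $\nu(\eps)=\limsup\int\#\{P:D_P\geq(1-\eps)T\}\dd m$. Apply Proposition
\ref{prop:flat} to the Gaussians of widths $(h^{1/2\pm\eps},h^{1/2\pm2\eps})$. Both
points $gn^\pm a_{\pm2\eps T}$ then have law $m$, up to $o(1)$. We may restrict to
$|z|,|w|\leq e^{-(1-3\eps)T}$ and $|x|,|y|\leq e^{-(1-5\eps)T}$.

Suppose that $P$ has depth at least $(1-\eps)T$ at one of these two points. By
\eqref{eq:move}, $D_P(g)\geq(1-3\eps)T-C$. This in turn implies
$D_P(gn^+a_{2\eps T})\geq(1-6\eps)T$ for all the $n^+$ considered. Given $g$ and $P$, pair
\eqref{eq:move} with a unit vector of $P$. The two depth conditions then confine $z$ and
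$w$, respectively, to slabs of width $Ce^{-(1+\eps)T}=o(\sqrt h)$ with the same normal.
By Lemma \ref{lem:basic}, the norm of $\cF$ between these slabs tends to $0$. Summing
\eqref{eq:excl} over the boundedly many lifts gives $2\nu(\eps)\leq\nu(6\eps)$. As $\nu$
is bounded and monotone, $\nu(0^+)=0$.
\end{proof}

\section{Concentration on special submanifolds}\label{sec:conc}

From here until the end of Section \ref{sec:main}, we suppose that $\cK=\supp\mu$ is not
the whole of $S^*M$.

\medskip\noindent\textbf{Convention.} Fix a small $\eta>0$. Choose $\cP$, possibly empty,
such that $\cK_\cP\subset\cK'$ and $\mu(\cK'\setminus\cK_\cP)\leq\eta$. By Proposition
\ref{prop:depth}, choose a small $\eps>0$ such that, for small $h$,
\begin{equation}\label{eq:eps}
m(D\geq(1-2\eps)T)\leq\eta,\qquad m(|D-T/2|\leq2\eps T)\leq\eta .
\end{equation}
The constants in $O(\eta)$ are absolute. The constants $C$ may depend on $\cP$.

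\medskip
We will use Beurling's gap theorem (\cite{Koo}, Chapter VII.A). It states that if
$f\in L^1(\R)$ vanishes on disjoint intervals $(s_j,t_j)\subset(1,+\infty)$ with
$\sum(t_j/s_j-1)^2=\infty$, and if $\hat f$ vanishes on an interval, then $f=0$. When
$t_j/s_j$ is constant, this extends to tempered distributions: convolve with a test
function, then multiply by a Schwartz function with small spectrum.

\begin{lem}\label{lem:dense}
Let $g_1$ lie on the $u^+$-orbit of a backward recurrent point of $\cK\setminus\cK'$, and
let $g_2\notin\cK'$. Consider the sums $w_1+w_2$, where $w_1,\cF w_2\in C_c^\infty(\R)$
are supported in $\{x:g_1u^+_x\notin\cK\}$ and $\{y:g_2u^-_y\notin\cK\}$ respectively, and
$\cF$ has phase $xy$. These sums are dense in $\mathcal S(\R)$.
\end{lem}

\begin{proof}
By \eqref{eq:Kprime}, the second set contains an interval. Let $g$ be the recurrent
point, with $ga_{-t_j}\to g$. By \eqref{eq:Kprime} again, there is a compact interval
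$I\not\ni0$ such that $ga_{-t_j}u^+_x\notin\cK$ for $x\in I$ and large $j$. Hence
$gu^+_x\notin\cK$ for $x\in e^{2t_j}I$. By Beurling's theorem, a tempered distribution
which annihilates all the sums is zero.
\end{proof}

\begin{prop}\label{prop:conc}
One has $\mu(\cK_\cP)\geq1-O(\eta)$ and $\limsup m(D\geq(\frac12-2\eps)T)=O(\eta)$.
\end{prop}

\begin{proof}
Let $\theta=\mu(\cK_\cP)$. We proceed in several stages.
\begin{enumerate}
\item \emph{Setting.} Let $\ell=\ell(h)$ tend to infinity slowly. By weak convergence and
Proposition \ref{prop:depth}, we can arrange that $m(D\geq\ell)\to\theta$. We can also
arrange that, with $m$-probability tending to $1$, every lift with
$\ell/3\leq D_P\leq(1-\eps/2)T$ satisfies $D_P\geq3\ell$ and
$|\alpha_P|/|\beta_P|\notin[\ell^{-4},\ell^4]$. Set $\kappa=\ell^{-1/2}$ and
\[
E^+=\{\exists P:\ \ell\leq D_P\leq(1-\eps)T,\ |\alpha_P|\leq\kappa|\beta_P|\}.
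\]
Define $E^-$ by exchanging $\alpha$ and $\beta$.

Apply Proposition \ref{prop:flat} to Gaussians with $p'=h/p=h^{(1+\eps)/4}$ and
$q'=h/q=\ell\sqrt h$, and use \eqref{eq:observe} with $t_c=0$. We may restrict to
\[
|z|,|w|\leq\ell e^{-\eps T/2},\qquad |x|,|y|\leq\ell^2 .
\]
The law of $g^+$ corresponds to the widths $(h^{1/2-\eps/4},1/\ell)$. It is coupled with
$m$ through factors $u^+$ of size at most $\ell^{-2/3}$, factors $u^-$ of size at most
$h^{1/3}$, and slow factors of size at most $\ell e^{-(1-\eps/2)T}$. By \eqref{eq:move},
with probability tending to $1$, every lift with $\ell/2\leq D_P(g^+)\leq(1-\eps)T$
satisfies, at $g^+$,
\begin{equation}\label{eq:dicho}
D_P\geq2\ell,\quad\text{and either}\quad|\alpha_P|\leq\kappa|\beta_P|
\quad\text{or}\quad|\alpha_P|\geq\ell^3|\beta_P| .
\end{equation}
The symmetric statement holds for $g^-$. By \eqref{eq:eps}, outside an event of
probability $O(\eta)$, these couplings preserve membership of $E^+$ and of $E^-$, and
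$E^+\cup E^-=\{D\geq\ell\}$. Hence
\begin{equation}\label{eq:lower}
\PP(g^+\in E^+)+\PP(g^-\in E^-)\geq\theta+m(E^+\cap E^-)-O(\eta).
\end{equation}
The event $\Omega^\pm=\{D(o_\pm)\geq\ell\}$ depends only on $g$, and coincides with
$\{D(g^\pm)\geq\ell\}$ up to probability $o(1)$. Restricted to the complement of
$\Omega^+$, the law of $o_+u^+_x$ converges to $\mu|_{\cK\setminus\cK_\cP}$. The same holds
for $\Omega^-$ and $o_-u^-_y$.

\item \emph{The conditions $g^+\in E^+$ and $g^-\in E^-$ exclude each other.} Given $g$,
each involves boundedly many lifts; fix one on each side. Pair \eqref{eq:move} with
$\beta_P/|\beta_P|^2$, and note that $|z|^2\leq\kappa$. Doing the same for $g^-$, we obtain
conditions of the form
\[
|c+\langle z,\mathbf a\rangle+ix|\leq2\kappa,\qquad
|c'+\langle w,\mathbf b\rangle+iy|\leq2\kappa .
\]
The real parts define a pair of slabs, and so do the imaginary parts. For the phase
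\eqref{eq:phase}, the products of the normals are
$e^{-T}\re\langle\mathbf a,\mathbf b\rangle$ and
$1+e^{-T}\re\langle\mathbf a,\mathbf b\rangle$. One of them has modulus at least
$\frac12$. By Lemma \ref{lem:basic}, the operator norm in \eqref{eq:excl} is at most
$C\kappa=o(1)$.

\item \emph{One has $\PP(g^+\in E^+,\,g\notin\Omega^-)\leq\eta+o(1)$, and symmetrically.}
Let $Z_g$ be the set of $z$ such that $o_+n^+(z,x(z))\in E^+$ for some
$|x(z)|\leq\ell^2$. The corresponding lift has $|\alpha_P|\leq3\ell^2|\beta_P|$ for all
$|x|\leq\ell^2$. By \eqref{eq:dicho}, up to $o(1)$ in $L^2$, the function
$\one_{Z_g}f^+_g$ is supported in $|x-x(z)|\leq2\kappa$.

Let $\cF_x$ be the Fourier transform in $x$ alone. It follows that the density
\[
(g,y)\mapsto\one_{g\notin\Omega^-}\int_{Z_g}|\cF_xf^+_g(z,y)|^2\dd z
\]
changes by $o(1)$ in $L^1$ under any fixed translation of $y$. Push it forward by
$(g,y)\mapsto o_-u^-_y$. Any limit is $u^-$-invariant. By Plancherel's formula in $z$, it
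is also dominated by $\mu|_{\cK\setminus\cK_\cP}$. By \eqref{eq:Kprime}, it is carried by
$\cK'\setminus\cK_\cP$, so its mass is at most $\eta$.

\item \emph{One has $\PP(g\notin\Omega^+\cup\Omega^-)\leq2\eta+o(1)$.} For
$\psi\in\mathcal S(\R)$, let $\nu_\psi$ be the image, under
$(g,x,y)\mapsto(o_+u^+_x,o_-u^-_y)$, of the density
\[
\frac{\one_{g\notin\Omega^+\cup\Omega^-}}{2\pi}\int\Big|\int\overline{\psi(x')}
e^{ix'y}f^+_g(z,x+x')\dd x'\Big|^2\dd z .
\]
Its mass is $\|\psi\|^2\,\PP(g\notin\Omega^+\cup\Omega^-)$. In the limit, its marginals are
dominated by the convolutions of $\mu|_{\cK\setminus\cK_\cP}$ with $|\psi(-\,\cdot)|^2$
along $u^+$, and with $|\cF\psi(-\,\cdot)|^2$ along $u^-$.

Let $(\psi_j)_{j\geq0}$ be the Hermite functions. Along a subsequence, $\nu_{\psi_0}$ and
$\sum_j(1+j)^{-2}\nu_{\psi_j}$ converge to finite measures $\nu$ and $\nu_*$. Outside a set
of $\nu$-measure $2\eta$, the pair $(g_1,g_2)$ satisfies the hypotheses of Lemma
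\ref{lem:dense}. For such a pair and any $\delta>0$, write $\psi_0=w_1+w_2+w_3$, with
$w_1,w_2$ as in the lemma and $\sum(1+j)^2|\langle w_3,\psi_j\rangle|^2\leq\delta$.

The measures $\nu_{w_1}$ and $\nu_{w_2}$ tend to zero on a neighbourhood of $(g_1,g_2)$, in
view of their marginals. By the Cauchy--Schwarz inequality, $\nu\leq3\delta\nu_*$ on this
neighbourhood, hence on the union of all such neighbourhoods. Letting $\delta\to0$, the
mass of $\nu$ is at most $2\eta$.

\item \emph{Conclusion.} Apply \eqref{eq:excl} with $\Omega=\Omega^+\cap\Omega^-$. By
items 2 to 4, the left-hand side of \eqref{eq:lower} is at most $2\theta-1+O(\eta)$.
Therefore
\begin{equation}\label{eq:overlap}
1-\theta=O(\eta),\qquad m(E^+\cap E^-)=O(\eta).
\end{equation}
Now let $\Omega_0=\{D(g)\geq(\frac12+\frac\eps4)T\}$. On $\Omega_0$, some lift has
$|\beta_P(g^+)|\leq e^{-T}$ and $|\alpha_P(g^+)|\leq e^{-\eps T/5}$. So either
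$g^+\in E^-$ or $D(g^+)\geq(1-\eps)T$. By \eqref{eq:eps} and \eqref{eq:overlap},
$\PP(g\in\Omega_0,\,g^+\in E^+)=O(\eta)$, and symmetrically for $g^-$. Applying
\eqref{eq:excl} to the complement of $\Omega_0$, and using \eqref{eq:lower}, we get
$\PP(g\in\Omega_0)=O(\eta)$.

Finally, through $gn^+$, the point $g$ is coupled with $m$ by fast factors of size $o(1)$
and slow factors of size at most $Te^{-(1+\eps)T/2}$. Hence
$m(D\geq(\frac12+\eps)T)=O(\eta)$, and \eqref{eq:eps} ends the proof.\qedhere
\end{enumerate}
\end{proof}

\section{Counting along fast horocycles}\label{sec:count}

We now measure how strongly the visits constrain a geodesic, and compare this with what
the flat model allows. Let $J=[-0.45T,0.45T]$. Let $t_0$ be a large constant with
$e^{2t_0}\in\Z$. The constants $C$ do not depend on $t_0$.

\subsection{Rising and falling steps}

\begin{defn}
A \emph{step} is an interval $[jt_0,(j+1)t_0]$, $j\in\Z$. It is \emph{rising}
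(respectively \emph{falling}) for $g$ if, for some $P$, the function $D_P(ga_t)$ is
increasing (respectively decreasing) on this interval, with values in
$[0,(\frac12-\eps)T]$. We write $\rho^+(g,B)$ and $\rho^-(g,B)$ for the total lengths of
the rising and of the falling steps contained in $B$.

A displacement is \emph{harmless} for a step if, during the step, its fast factors have
size at most $e^{-T/20}$ and its slow factors have size at most
$e^{-(1/2-7\eps/8)T}$.
\end{defn}

For a finite set $A\subset\Z$, let $\Lambda(A)$ be the best constant in the inequality
$\|c*c\|_{\ell^2}^2\leq\Lambda(A)\|c\|_{\ell^2}^4$, for sequences $c\geq0$ supported in $A$.
One has $\Lambda(A)\leq\#A$.

\begin{defn}
Let $B=[t_1,t_2]$ be a union of steps, and let $\cE\subset\cX$. Cut each of the segments
$\{gu^+_x:0\leq x<e^{-2t_1}\}$ and $\{gu^-_y:0\leq y<e^{2t_2}\}$ into $e^{2|B|}$ equal
pieces, and let $A^+_g$ and $A^-_g$ be the sets of indices of the pieces which meet $\cE$.
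We set
\[
\Lambda^+_B(\cE)=\sup_g\Lambda(A^+_g),\qquad \Lambda^-_B(\cE)=\sup_g\#A^-_g .
\]
\end{defn}

Both quantities are at most $e^{2|B|}$.

\begin{prop}\label{prop:steps}
Let $\cE$ consist of harmless displacements of points for which the step $B$ is rising.
Then $\Lambda^+_B(\cE)\leq C$. The same holds for falling steps and $\Lambda^-_B$.
\end{prop}

\begin{proof}
By \eqref{eq:move}, at the final time of $B$, every point of $\cE$ has a lift such that
\begin{equation}\label{eq:weak}
|\alpha_P|\leq3|\beta_P|,\qquad 0<|\beta_P|\leq2e^{-t_0}.
\end{equation}
At that time the segment has length $e^{2t_0}$, and its pieces have length $1$. Along it,
$\beta_P$ is constant and $\alpha_P$ varies by $ix\beta_P$. So, at the initial time of $B$,
the depth of $P$ at the origin of the segment is at least $-C$. There are at most $C$
such lifts, and each satisfies \eqref{eq:weak} on an interval of length at most $6$.
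Thus $\#A^+_g\leq C$. The other case is symmetric.
\end{proof}

\subsection{Exits and resonance}

\begin{defn}\label{def:exit}
Let $r$ and $b>0$ be multiples of $t_0$, and let $s=10^4b$. Suppose that $s\leq0.31T$ and
$[r-2s,r+b]\subset J$. The pair $(r,s)$ is an \emph{exit} of $g$ if
\begin{gather*}
D(ga_r)\leq b,\qquad k:=\rho^+(g,[r,r+b])\geq b/4,\\
\rho^+(g,[r-s,r])\leq b/8,\qquad \rho^-(g,[r-2s,r-s])\leq3s/4 .
\end{gather*}
\end{defn}

Given $r,s,k$, set $L=e^{2s}$ and $N=e^{2b}\leq e^{T/10^4}$, and define
\[
S=\{g'u^+_x:\ D(g')\leq b,\ \rho^+(g',[0,b])\geq k,\ |x|\leq1/N\},\qquad
F=\max\big(0,1-N^3\dist(\cdot,S)\big).
\]
For $g'$ as above, the depth is at most $2b$ during $[0,b]$. So each point of $\supp F$
satisfies \eqref{eq:weak} at the end of at least $k/t_0$ steps of $[0,b]$. Iterating the
count of Proposition \ref{prop:steps}, and summing over the choices of these steps, we
find
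\begin{equation}\label{eq:density}
\sup_g\int_0^1F(gu^+_x)\dd x\leq\varsigma:=C^{b/t_0}e^{-2k}.
\end{equation}
Note that $\varsigma\geq1/N$. Fix $\chi\in C_c^\infty((-2,2),[0,1])$ equal to $1$ on
$[-1,1]$, and let
\[
\psi_g(x)=\chi(x)F(ga_{r-s}u^+_xa_s),\qquad
\cR(g)=\sup_{|\xi|\geq L}\Big|\int\psi_g(x)e^{i\xi x}\dd x\Big| .
\]

\begin{defn}
Let $(r,s)$ be an exit of $g$. If $\cR(g)\leq N^{-2}$, we call $[r-s,r+b]$ a
\emph{$+$block} of $g$. Otherwise we call $[r-2s,r-s]$ a \emph{$-$block} of $g$.

A displacement is \emph{harmless} for this block if its factors have size at most
$e^{-T/20}$ throughout $[r-2s,r+b]$. There is one exception: for a $-$block, the factors
$u^+_x$ need only satisfy this bound at time $r-s$.
\end{defn}

On either kind of block, one does exponentially better than by counting step by step.
Let $\gamma=10^{-5}$.

\begin{prop}\label{prop:blocks}
Let $\cE$ consist of harmless displacements of points $g$ which have $B$ as a
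$\pm$block, with given values of $k$ and of $\rho=\rho^\pm(g,B)$. Then
\[
\Lambda^\pm_B(\cE)\leq C^{|B|/t_0}\,e^{2(|B|-\rho-\gamma|B|)} .
\]
\end{prop}

\begin{proof}
Consider first a $+$block. By \eqref{eq:conj}, a harmless displacement of $g$ moves
$ga_{r-s}u^+_xa_s$ by at most $Ce^{-T/20}=o(N^{-3})$, for $|x|\leq2$. Take a segment which
meets $\cE$ at a displacement of some $g_0$ with $\cR(g_0)\leq N^{-2}$. Parametrise it, at
time $r-s$, with this point as origin. Then $\psi=\psi_{g_0}$ is at least $\frac12$ on
every piece which meets $\cE$. These pieces have length $1/LN$.

Write $\psi=\psi_1+\psi_2$, where $\hat\psi_1=\chi(\cdot/L)\hat\psi$. By
\eqref{eq:density}, the mean of $\psi$ on any interval of length $1/L$ is at most
$\varsigma$. Hence
\[
\|\psi_1\|_\infty+\|\hat\psi_1\|_\infty\leq C\varsigma,\qquad
\|\psi_2\|_\infty\leq C,\qquad \|\hat\psi_2\|_\infty\leq CN^{-2}\leq C\varsigma^2 .
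\]
By interpolation, the Fourier multiplier $\psi_i$ maps $L^{4/3}$ to $L^4$ with norm at
most $C(\|\psi_i\|_\infty\|\hat\psi_i\|_\infty)^{1/2}\leq C\varsigma$. By duality,
$\|\hat f\|_4^2\leq C\varsigma\|f\|_2^2$ for every $f$ supported in
$\{\psi\geq\frac12\}$. Taking $f$ non-negative and constant on each piece gives
\[
\Lambda^+_B(\cE)\leq CLN\varsigma^2\leq C^{|B|/t_0}e^{2(|B|-2k)} .
\]
This proves the claim, since $2k\geq\rho+b/8\geq\rho+\gamma|B|$.

Consider now a $-$block. Move the factors $u^+$ of the displacement to the left. They
translate the variable $x$ by $O(e^{-T/20})$, which in $\cR$ only affects the cut-off
$\chi$. The other factors are controlled by \eqref{eq:conj}. Therefore
$\cR\geq N^{-2}/2$ on $\cE$.

Fix a base point $g$, and set $g_y=ga_{r-s}u^-_ya_{s-r}$. For $|y|\leq N^{-6}$, formula
\eqref{eq:mobius} and a change of variables give
\[
\int\psi_{g_y}(x)e^{i\xi x}\dd x=\int\psi_g(x)\exp\Big(\frac{i\xi x}{1+xy}\Big)\dd x+O(N^{-3}).
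\]
Suppose that $y_1,\dots,y_n$ lie in this range, are $N^{10}/L$-separated, and satisfy
$g_{y_i}\in\cE$. We get $n$ functions $\exp(i\xi_ix/(1+xy_i))$, with $|\xi_i|\geq L$, whose
integrals against $\psi_g$ have modulus at least $N^{-2}/4$. In the variable
$x/(1+xy_j)$, the difference between the phases $i$ and $j$ has a second derivative of
modulus at least $c|\xi_i||y_i-y_j|\geq cN^{10}$. By van der Corput's lemma, the scalar
products of these functions on $[-2,2]$ are $O(N^{-5})$. The Cauchy--Schwarz inequality
gives
\[
nN^{-2}\leq C(n+n^2N^{-5})^{1/2}.
\]
As $N\geq e^{2t_0}$ is large, $n\leq CN^4$. Covering $[0,1]$ by $N^6$ such ranges, we
obtain $\Lambda^-_B(\cE)\leq CN^{20}=Ce^{40b}$. To conclude,
$20b\leq s/4-\gamma s\leq|B|-\rho-\gamma|B|$.
\end{proof}

\subsection{An uncertainty inequality}

\begin{prop}\label{prop:ineq}
Suppose that $t_0$ is large enough, depending on $\eta,\cP,\eps$. Let
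$I=[t_c-0.2T,t_c+0.2T]$, with $|t_c|\leq0.25T$, and fix a sign. Assign measurably to each
$g$ a family of blocks of $g$ of this sign, contained in $I$, with disjoint interiors. Let
$\mathsf L(g)$ be their total length. Then, for small $h$,
\[
\int\big(\rho^+(g,I)+\rho^-(g,I)+\gamma\mathsf L(g)\big)\dd m(g)\leq|I|+2\eta T .
\]
\end{prop}

\begin{proof}
Let $W^\pm=\rho^\pm(\cdot,I)$, with $\gamma\mathsf L$ added on the side of the chosen sign.
For $\sigma\in\R$, set
\[
\cE^+=\{W^+\geq\sigma\},\qquad \cE^-=\{W^-\geq|I|+\eta T-\sigma\}.
\]
We prove that $m(\cE^+)+m(\cE^-)\leq1+o(1)$, uniformly in $\sigma$. The claim follows by
integration over $\sigma$.
\begin{enumerate}
\item \emph{Passing to the flat model.} Apply Proposition \ref{prop:flat} to Gaussians
with $p'=h/p=h^{3/8}$ and $q'=h/q=h^{0.255}$, and use \eqref{eq:observe}. We may restrict
to $e^{t_c}|z|,\,e^{-t_c}|w|\leq e^{-0.24T}$ and $|x|,|y|\leq h^{-1}$.

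The law of $g^+$ corresponds to the widths $(e^{-0.75T-t_c},e^{-0.49T-2t_c})$. By
Proposition \ref{prop:couple}, it is coupled with $m$ through slow factors of size at
most $e^{-0.54T}$ and fast factors of size at most $e^{-0.08T}$, at all times of $I$. For
the factors $u^-$, the bound holds on the whole of $J$. The symmetric statement holds for
$g^-$. These displacements are harmless for the steps in $I$, and for the blocks in $I$
of the corresponding sign.

Let $X_g$ be the set of $(z,x)$ for which $g^+$ is such a displacement of a point of
$\cE^+$, and define $Y_g$ likewise. By \eqref{eq:excl}, it is enough to show that
$\|\one_{Y_g}\cF\one_{X_g}\|\to0$ uniformly.

\item \emph{Choice of a subinterval.} Split $\cE^+$ and $\cE^-$ according to the rising
steps, the falling steps, the chosen blocks and their values of $k$. There are at most
$C^{T/t_0}$ classes. Fix a class on each side, and let $X\subset X_g$ and $Y\subset Y_g$ be
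the corresponding sets.

Partition the steps of $I$ into $O(1/\eps)$ intervals, without cutting any chosen block,
so that each interval is a single block or has length at most $\eps T$. On one of them,
say $B=[t_1,t_2]$, the contributions $W^\pm_B$ to $W^\pm$ satisfy
\begin{equation}\label{eq:excess}
W^+_B+W^-_B\geq|B|+c\eta\eps T .
\end{equation}

\item \emph{Freezing the slow variables.} Set $p_+=e^{-t_2-\theta_+T}$ and
$p_-=e^{t_1-\theta_-T}$. If $|B|\leq\eps T$, take $\theta_\pm=\frac12-\frac34\eps$.
Otherwise $B$ is a single block, of length at most $0.32T$; take $\theta_\pm=0.1$ for the
sign of the block, and $0.5$ for the other sign. In both cases,
$e^Tp_+p_-\geq e^{\eps T/2}$.

Apply Lemma \ref{lem:local} to the phase \eqref{eq:phase}, with $\delta<\eps/4$. We
thicken $X$ by $(p_+,e^{-2t_2})$ and $Y$ by $(p_-,e^{2t_1})$. This confines $z$ and $w$ to
balls of radii $Cp_+$ and $Cp_-$. It confines $x$ and $y$ to intervals of lengths
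$Ch^{-\delta}e^{-2t_1}$ and $Ch^{-\delta}e^{2t_2}$.

Replacing $z$ by the centre $z_0$ of its ball multiplies $g^+$ by
$n^+(z_0-z,O(p_+|z|))$. At times $t\leq t_2$, the slow part of this element has size at
most $Ce^{-\theta_+T}$, and its fast part has size at most $Ce^{-0.14T}$. It is therefore
harmless for the chosen $+$blocks in $B$, and for the steps of $B$ outside these blocks.
The same holds for $w$ on the other side.

\item \emph{The remaining estimate.} After item 3, $x$ and $y$ belong to sets $X_0$ and
$Y_0$ which do not depend on $z$ and $w$. The Fourier transform in $z$ is unitary, so we
must bound $\|\one_{Y_0}\cF_x\one_{X_0}\|$. On each side, cut $B$ into the chosen blocks
of that sign and the remaining steps. Propositions \ref{prop:steps} and
\ref{prop:blocks}, together with Lemma \ref{lem:iterate}, give
\begin{align*}
|Y_0|&\leq h^{-C\delta}C^{T/t_0}\,e^{2t_1}e^{2(|B|-W^-_B)},\\
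\|\hat f\|_4^4&\leq h^{-C\delta}C^{T/t_0}\,e^{-2t_2}e^{2(|B|-W^+_B)}\|f\|_2^4
\qquad\text{if }\supp f\subset X_0 .
\end{align*}
The thickening of $x$ and $y$ only adds a bounded number of translates. By H\"older's
inequality and \eqref{eq:excess},
\[
\|\one_Y\cF\one_X\|^4\leq h^{-C\delta}C^{T/t_0}e^{-2c\eta\eps T}+O(h^\infty).
\]
If $\delta$ is small and $t_0$ is large, the sum of these norms over all pairs of classes
tends to zero.\qedhere
\end{enumerate}
\end{proof}

\section{The support of semiclassical measures}\label{sec:main}

Proposition \ref{prop:ineq} leaves almost no room for exits. It remains to see that they
are frequent.

\begin{theorem}\label{thm:main}
Let $M=\Gamma\backslash G/K$ be a compact complex hyperbolic manifold, of complex
dimension $d\geq2$. Every semiclassical measure of the Laplacian on $M$ has support equal
to $S^*M$. Moreover, for every non-empty open set $U\subset M$, there is $c_U>0$ such that
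every eigenfunction $\varphi$ satisfies
\[
\|\varphi\|_{L^2(U)}\geq c_U\|\varphi\|_{L^2(M)} .
\]
\end{theorem}

\begin{proof}
The second claim follows from the first. Indeed, along a sequence which violates it, the
eigenvalues tend to infinity, by analyticity and because eigenspaces have finite
dimension. A subsequence then has a semiclassical measure which vanishes above $U$.

Suppose that the first claim fails, and keep the previous notation. Let $D_0$ be a
constant, large in terms of $t_0$. Let $g$ have law $m$, and write $D(t)=D(ga_t)$.
\begin{enumerate}
\item \emph{Most steps are regular.} Call a step in $J$ regular if:
\begin{itemize}
\item $D_0^2\leq D(t)\leq(\frac12-\eps)T$ throughout the step;
\item every $D_P(ga_t)$ which reaches $D_0$ during the step is monotone on it;
\item the step is not both rising and falling.
\end{itemize}
For $t\in J$, the laws of $g$ and $ga_t$ are coupled through fast factors of size $o(1)$
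and slow factors of size at most $e^{-0.54T}$. By Proposition \ref{prop:conc} and item 1
of Proposition \ref{prop:depth}, each step satisfies the first two conditions with
probability $1-O(\eta)$. It is then rising or falling.

Proposition \ref{prop:ineq} now has two consequences. First, for every choice of blocks
allowed there,
\begin{equation}\label{eq:few}
\int\mathsf L\,\dd m=O(\eta)T .
\end{equation}
Second, the set $\cI\subset J$ of times outside regular steps satisfies
$\int|\cI|\dd m=O(\eta)T$. On a regular step, $D$ and all the depths $D_P\geq D_0$ have
the same slope, which is $+1$ if the step is rising and $-1$ if it is falling.

\item \emph{The depth returns to small values.} Suppose that $|\cI|\leq10^{-3}T$, and that
$D>0.07T$ on $J$. If $D'(t)=-1$, the deepest lift at time $t$ has a decreasing depth,
larger than $D_0$, on $[t,t+0.06T]$. So all regular times in this interval are falling.
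Since $\cI$ is short, it follows by induction that all later regular times are falling.

Thus $D$ has slope $+1$ up to some time, and slope $-1$ afterwards except on $\cI$. Its
maximum is at least $(0.07+0.45-0.002)T$. Then $D>T/2$ on a set of length at least
$0.018T$, which is contained in $\cI$. This is absurd.

Therefore, with probability at least $\frac12$, the set $\{t\in J:D(t)\leq0.08T\}$ has
length at least $0.01T$. By Fubini's theorem and the coupling of item 1,
\[
m\big(D(0.3T)\leq0.09T\big)\geq\tfrac1{200}-o(1).
\]

\item \emph{Good times.} On this last event, call $t\in[0.2T,0.3T]$ good if it lies in a
regular falling step, and if $\cI$ has density at most $10^{-7}$ in every interval
containing $t$. Since $D$ increases by at most $0.09T$ over $[0.2T,0.3T]$, the regular
falling times in this interval have length at least $0.005T-|\cI|$. By the
Hardy--Littlewood maximal inequality, the expected length of the set of good times is at
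least $(10^{-5}-O(\eta))T$.

\item \emph{Each good time is close to an exit.} Let $t$ be good, and let $P$ be the
deepest lift at time $t$. Its depth vanishes at $r_0=t+D(t)\leq0.39T$. It has its maximum
$H\geq D_0^2$ at the time $r_0-H\leq t$. One has $H\leq0.51T$, since otherwise
$[r_0-0.51T,r_0-0.5T]\subset\cI$.

Let $r$ be a multiple of $t_0$ nearest to $r_0$. Choose $s=10^4b\in[0.59H,0.6H]$, with $b$
a multiple of $t_0$. The interval $[r-2s,r+b]$ lies in $J$ and contains $t$, so it meets
$\cI$ in a set of length at most $0.003b$. We check the conditions of Definition
\ref{def:exit}, noting that $D_0$ is negligible compared with $b$.

The regular steps in $[r_0-H,r_0-D_0]$ are falling. This gives
$\rho^+(g,[r-s,r])\leq b/8$. Integrating $D'$ from $t$ to $r$, it also gives
$D(r)\leq b/4$. Since $D(r+b)\geq0$, we then have
$\rho^+(g,[r,r+b])\geq\frac38b-0.003b\geq b/4$. Lastly, the interval $[r-2s,r_0-H]$ has
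length at least $0.29s$, and its regular steps are rising. Hence
$\rho^-(g,[r-2s,r-s])\leq3s/4$.

So $(r,s)$ is an exit. Whatever the sign of its block $B$, the time $t$ belongs to the
concentric interval $3B$.

\item \emph{Conclusion.} By the Vitali covering lemma, each $g$ has a family of disjoint
blocks whose total length is at least $\frac19$ of the length of the set of good times.
Each block has length at most $0.32T$. It therefore lies in one of the eleven intervals
$I$ with $t_c\in0.05T\,\Z$ and $|t_c|\leq0.25T$. Sorting the blocks by interval and by
sign, \eqref{eq:few} and item 3 give $10^{-5}=O(\eta)$, with an absolute constant. This
is false for small $\eta$.\qedhere
\end{enumerate}
\end{proof}

\section{An application to complex zeros}\label{sec:appl}

Zelditch \cite{Zel} determined the limit of the complex zeros of a quantum ergodic
sequence of eigenfunctions. He noted that quantum unique ergodicity would extend the
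result to the whole sequence. His argument only requires full support.

\begin{prop}
Let $M$ be as in Theorem \ref{thm:main}. On a Grauert tube $\{|\xi|<\tau_0\}$ of small
radius, every sequence of normalised eigenfunctions with $\lambda\to+\infty$ satisfies
\[
\frac1\lambda\log|\varphi^\C|\to|\xi|\ \text{ in }L^1_{\rm loc},\qquad
\frac1\lambda[\varphi^\C=0]\to\frac i\pi\partial\overline\partial|\xi|\ \text{ as currents.}
\]
\end{prop}

\begin{proof}
On $X_\tau$, the supremum and the $L^2$ norm of $\varphi^\C$ are both
$e^{\tau\lambda+o(\lambda)}$ \cite{Zel}. The plurisubharmonic functions
$\lambda^{-1}\log|\varphi^\C|$ therefore form a relatively compact family in
$L^1_{\rm loc}$, and any plurisubharmonic limit $\psi$ satisfies $\psi\leq|\xi|$.

Suppose that $\psi<\tau$ at a point of $X_\tau$. By Hartogs' lemma, the normalised measures
$|\varphi^\C|^2$ tend to zero, along a subsequence, on a non-empty open subset of $X_\tau$.
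In view of Section \ref{sec:grauert}, this contradicts Theorem \ref{thm:main}. Hence
$\psi=|\xi|$, and the Poincar\'e--Lelong formula gives the second limit.
\end{proof}

\appendix

\section{Estimates for the Fourier transform}

In this section, $\cF$ is the unitary Fourier transform on $\R^n$ with phase $x\cdot\xi$.

\begin{lem}\label{lem:basic}
For measurable sets $X$ and $Y$,
\[
\|\one_Xf\|^2+\|\one_Y\cF f\|^2\leq(1+\|\one_Y\cF\one_X\|)\|f\|^2 .
\]
If $X\subset\{|x\cdot\mathbf a-c|\leq\kappa\}$ and
$Y\subset\{|\xi\cdot\mathbf b-c'|\leq\kappa\}$, then
$\|\one_Y\cF\one_X\|\leq\kappa|\mathbf a\cdot\mathbf b|^{-1/2}$.
\end{lem}

\begin{proof}
The first claim is the inequality $\|\Pi+\Pi'\|\leq1+\|\Pi'\Pi\|$ for orthogonal
projectors. For the second, choose linear coordinates in which $x\cdot\mathbf a=x_1$ and
$\xi\cdot\mathbf b=(\mathbf a\cdot\mathbf b)\xi_1$, and use the Hilbert--Schmidt norm in the
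first variable.
\end{proof}

The next lemma is an almost orthogonality argument of the kind used in \cite{BD}.

\begin{lem}\label{lem:local}
Let $X,Y$ lie in a ball of radius $h^{-C}$. Let $Q,Q'$ be centred boxes with sides
$l_i,l'_i\in[h^C,h^{-C}]$, and let $\delta>0$. Then
\[
\|\one_Y\cF\one_X\|\leq C_n\sup_{R,R'}\|\one_{(Y+Q')\cap R'}\cF\one_{(X+Q)\cap R}\|+O(h^\infty),
\]
where $R$ and $R'$ range over the boxes with sides $l_i+h^{-\delta}/l_i'$ and
$l_i'+h^{-\delta}/l_i$ respectively.
\end{lem}

\begin{proof}
Choose a function between $\one_X$ and $\one_{X+Q}$ which is smooth at the scale of $Q$.
Split it, by a partition of unity, into pieces $\chi_k$ supported in boxes $R$. In the
same way, construct pieces $\chi'_j$ for $Y$, and let $A_{jk}=\chi'_j\cF\chi_k$.

The product $A_{jk}A_{j'k'}^*$ vanishes unless $k$ and $k'$ are at bounded distance. By
integration by parts, it is $O(h^\infty)$ unless $j$ and $j'$ are also at bounded
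distance. The same holds for $A_{jk}^*A_{j'k'}$, with the roles exchanged. There are
polynomially many pieces, so the Cotlar--Stein lemma applies.
\end{proof}

\begin{lem}\label{lem:iterate}
Cut an interval of $\R$ into equal pieces, keep some of them, and repeat this operation
inside each kept piece, with the same number of pieces throughout a given stage. Suppose
that, at stage $i$, every set $A$ of kept indices satisfies $\Lambda(A)\leq\Lambda_i$. If
$f$ is supported in the final pieces, of length $l$, then
\[
\|f*f\|_2^2\leq l\,\prod_i(3\Lambda_i)\,\|f\|_2^4 .
\]
\end{lem}

\begin{proof}
Let $f_j$ be the restrictions of $f$ to the pieces of the first stage, and let
$c_j=\|f_j*f_j\|_2^{1/2}$. The scalar product
$\langle f_{j_1}*f_{j_2},f_{j_3}*f_{j_4}\rangle$ vanishes unless
$|j_1+j_2-j_3-j_4|\leq1$. By H\"older's inequality on the Fourier side, its modulus is at
most $c_{j_1}c_{j_2}c_{j_3}c_{j_4}$. Hence
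\[
\|f*f\|_2\leq(3\Lambda_1)^{1/2}\sum_j\|f_j*f_j\|_2 .
\]
Iterate, and use $\|f*f\|_2\leq l^{1/2}\|f\|_2^2$ on each final piece.
\end{proof}

\begin{thebibliography}{ELMV12}

\bibitem[ADM25]{ADM} J.~Athreya, S.~Dyatlov and N.~Miller. Semiclassical measures for
complex hyperbolic quotients. \emph{Geom. Funct. Anal.}, 2025. arXiv:2402.06477.

\bibitem[BD18]{BD} J.~Bourgain and S.~Dyatlov. Spectral gaps without the pressure
condition. \emph{Ann. of Math.} 187, 2018.

\bibitem[BdM78]{BdM} L.~Boutet de Monvel. Convergence dans le domaine complexe des
s\'eries de fonctions propres. \emph{C. R. Acad. Sci. Paris} 287, 1978.

\bibitem[CD26]{CD} A.~Cohen and S.~Dyatlov. A $1/64$ spectral gap for surfaces with
$\delta=1/2$. arXiv:2609.30261.

\bibitem[CLT26]{CLT} A.~Cohen, Z.~Li and Z.~Tao. Escape of mass for finite-area
hyperbolic surfaces. arXiv:2610.37573.

\bibitem[Del23]{Del} A.~Deleporte. The Szeg\H{o} kernel in analytic regularity and
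analytic Fourier Integral Operators. arXiv preprint, June 2023.

\bibitem[DJ18]{DJ} S.~Dyatlov and L.~Jin. Semiclassical measures on hyperbolic surfaces
have full support. \emph{Acta Math.} 220, 2018.

\bibitem[DJ24]{DJez} S.~Dyatlov and M.~J\'ez\'equel. Semiclassical measures for
higher-dimensional quantum cat maps. \emph{Ann. Henri Poincar\'e} 25, 2024.

\bibitem[DJN22]{DJN} S.~Dyatlov, L.~Jin and S.~Nonnenmacher. Control of eigenfunctions on
surfaces of variable curvature. \emph{J. Amer. Math. Soc.} 35, 2022.

\bibitem[DZ16]{DZ} S.~Dyatlov and J.~Zahl. Spectral gaps, additive energy, and a fractal
uncertainty principle. \emph{Geom. Funct. Anal.} 26, 2016.

\bibitem[ELMV12]{ELMV} M.~Einsiedler, E.~Lindenstrauss, Ph.~Michel and A.~Venkatesh. The
distribution of closed geodesics on the modular surface, and Duke's theorem.
\emph{Enseign. Math.} 58, 2012.

\bibitem[Kel10]{Kel} D.~Kelmer. Arithmetic quantum unique ergodicity for symplectic
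linear maps of the multidimensional torus. \emph{Ann. of Math.} 171, 2010.

\bibitem[KM25]{KM} E.~Kim and N.~Miller. Semiclassical measures on hyperbolic manifolds.
arXiv:2503.01528.

\bibitem[Koo88]{Koo} P.~Koosis. \emph{The logarithmic integral I}. Cambridge University
Press, 1988.

\bibitem[Kos69]{Kos} B.~Kostant. On the existence and irreducibility of certain series of
representations. \emph{Bull. Amer. Math. Soc.} 75, 1969.

\bibitem[NV21]{NV} P.~Nelson and A.~Venkatesh. The orbit method and analysis of
automorphic forms. \emph{Acta Math.} 226, 2021.

\bibitem[SV07]{SV} L.~Silberman and A.~Venkatesh. On quantum unique ergodicity for
locally symmetric spaces. \emph{Geom. Funct. Anal.} 17, 2007.

\bibitem[Tom75]{Tom} P.~Tomas. A restriction theorem for the Fourier transform.
\emph{Bull. Amer. Math. Soc.} 81, 1975.

\bibitem[Zel07]{Zel} S.~Zelditch. Complex zeros of real ergodic eigenfunctions.
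\emph{Invent. Math.} 167, 2007.

\end{thebibliography}
\end{document}
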